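\documentclass{amsart}
\usepackage{amssymb,fullpage,hyperref}
\newcommand{\K}{\mathbb K}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\Ad}{\mathbb A}
\newcommand{\OO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\oo}{\mathfrak o}
\newcommand{\pp}{\mathfrak p}
\newcommand{\PP}{\mathfrak P}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fs}{\mathfrak s}
\newcommand{\N}{\mathrm N}
\newcommand{\B}{\mathrm B}
\newcommand{\bs}{\backslash}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\nr}{nr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\fix}{fix}
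\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\title{Sharp trace estimates for congruence hyperbolic surfaces and $3$-orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a congruence lattice in $\PGL(2,\R)$ or $\PGL(2,\CC)$ of covolume $V$, with trace field of degree $d$. For a test function bounded by $1$ and supported in a ball of volume $x$, we bound the hyperbolic part of the trace formula by $C_\eps^{d}(Vx)^\eps(V^{1/2}x^{3/4}+x)$, and also by $V^{1/2+\eps}x^{C_\eps}$. This lowers Fr\k{a}czyk's exponent $11/12$ to the optimal value $1/2$ and removes the restriction on the support. The term $V^{1/2}x^{3/4}$ is attained in the entire range $x\le V^{2/3}$, at the end of which it reaches the size of the identity term. Towers of number fields show that the factor $C_\eps^d$ cannot be removed. When $d=o(\log V)$ we deduce, for co-compact lattices, the optimal radius in Benjamini--Schramm convergence and Sarnak's density hypothesis.
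\end{abstract}
\maketitle

\section{Introduction}

Let $\K$ be $\R$ or $\CC$, put $h=[\K:\R]$, and let $G=\PGL(2,\K)$ act on the hyperbolic space $\HH=\HH^{h+1}$. For $R\ge1$ let $\B(R)\subset G$ be the set of elements moving a fixed base point by at most $R$. Its volume is comparable to
$$x:=e^{hR}.$$
For an arithmetic lattice $\Gamma\subset G$ we write $V=\Vol(\Gamma\bs G)=\Vol(\Gamma\bs\HH)$, and we denote by $k,d,\Delta$ its invariant trace field, the degree of $k$ and the absolute discriminant of $k$. Let $W$ be the set of semisimple elements of $G$ of infinite order. This paper is about the size of
$$I_\Gamma(R):=\sum_{[\gamma]\subset\Gamma\cap W}\Vol(\Gamma_\gamma\bs G_\gamma)\int_{G_\gamma\bs G}\mathbf 1_{\B(R)}(g^{-1}\gamma g)\,dg=\int_{\Gamma\bs G}\sum_{\gamma\in\Gamma\cap W}\mathbf 1_{\B(R)}(g^{-1}\gamma g)\,dg.$$
This quantity majorizes the contribution of $W$ to Selberg's trace formula for every test function $f$ with $\|f\|_\infty\le1$ supported in $\B(R)$. For co-compact $\Gamma$ we let $I^*_\Gamma(R)$ be the same sum over all non-trivial classes, torsion included.

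The main theorem of Fr\k{a}czyk \cite{Fr} says that, for a small absolute constant $\eta$ and $R\le\eta d+O(1)$, one has $I_\Gamma(R)\ll V\Delta^{-4/9}$ for all arithmetic lattices and $I_\Gamma(R)\ll V^{11/12}\Delta^{-4/9}$ for congruence lattices. We prove:

\begin{theorem}\label{thm:main}
For every $\eps>0$ there is $C=C(\eps)$ such that the following holds for all $R\ge1$ and all congruence arithmetic lattices $\Gamma\subset G$.
\begin{enumerate}
\item $I_\Gamma(R)\le e^{Cd}(Vx)^\eps\,(V^{1/2}x^{3/4}+x)$. If $\Gamma$ is co-compact, the same bound holds for $I^*_\Gamma(R)$.
\item $I_\Gamma(R)\le e^{CR}\,V^{1/2+\eps}\Delta^{-1/4}$.
\item $I_\Gamma(R)\le e^{CR}\,V(2\pi)^d\Delta^{-1+\eps}$. This holds for non-congruence arithmetic lattices as well.
\end{enumerate}
\end{theorem}

By (1) and (2), the factor $e^{Cd}$ in the bound for $I_\Gamma(R)$ may be replaced by $e^{C\min(d,R)}$. One always has $d\le O(\log V)+O(1)$, so this factor is $V^{o(1)}$ unless both $d$ and $R$ are $\gg\log V$. It is natural to hope that it can be deleted, and that torsion can be allowed in (2). Neither is the case, and the exponents cannot be lowered.

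\begin{theorem}\label{thm:sharp}\leavevmode
\begin{enumerate}
\item Let $0\le\theta\le2/3$. There are commensurable torsion-free co-compact congruence lattices $\Gamma\subset G$ with $V\to\infty$, and radii $R$ with $x=V^{\theta+o(1)}$, such that $I_\Gamma(R)\ge V^{1/2-o(1)}x^{3/4}$. For $\theta=0$ the radius can be kept constant.
\item For every $C>0$ there are $c>0$, co-compact congruence lattices $\Gamma\subset\PGL(2,\R)$ with $d\to\infty$, and radii $R$, such that $I_\Gamma(R)\ge e^{Cd}(Vx)^{c}(V^{1/2}x^{3/4}+x)$.
\item There are $c>0$ and co-compact congruence lattices $\Gamma\subset\PGL(2,\R)$ with $d\to\infty$ such that $I_\Gamma^*(1)\ge V^{1/2+c}$.
\end{enumerate}
\end{theorem}

So the exponents in Theorem \ref{thm:main}(1) are sharp in the whole range $x\le V^{2/3}$ in which the bound is smaller than the identity term $V$. The second summand $x$ is the order of $I_\Gamma(R)$ for a fixed co-compact $\Gamma$ as $R\to\infty$. We do not claim that the bound is sharp for $V^{2/3}<x<V^2$.

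\subsection{Benjamini--Schramm convergence}
The $R$-thin part $(\Gamma\bs\HH)_{\le R}$ is the image of the set of points that some non-trivial element of $\Gamma$ moves by at most $R$.

\begin{corollary}\label{cor:thin}
Let $\Gamma\subset G$ range over co-compact congruence lattices and let $\eps>0$.
\begin{enumerate}
\item If $\Gamma$ is torsion-free and $R\ge1$, then $\Vol((\Gamma\bs\HH)_{\le R})\le e^{C(\eps)R}V^{1/2+\eps}\Delta^{-1/4}$. The exponent $1/2$ is optimal.
\item If $V\to\infty$, $d=o(\log V)$ and $R=(\frac2{3h}-\eps)\log V$, then $\Vol((\Gamma\bs\HH)_{\le R})=o(V)$. There is such a sequence in which the $(\frac2{3h}+o(1))\log V$-thin part is the whole manifold.
\end{enumerate}
\end{corollary}

\subsection{Density of exceptional eigenvalues}
For $0\le s\le1/2$ let $N_\Gamma(s)$ be the number of Laplace eigenvalues of $\Gamma\bs\HH$ in $[0,h^2(\frac14-s^2)]$, counted with multiplicity.

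\begin{corollary}\label{cor:density}
Every co-compact congruence lattice $\Gamma\subset G$ satisfies $N_\Gamma(s)\le e^{C(\eps)d}\,V^{1-2s+\eps}$.
\end{corollary}

This is Sarnak's density hypothesis for every family with $d=o(\log V)$. We do not know how to remove the factor $e^{Cd}$ here, although Selberg's eigenvalue conjecture predicts that one can.

\subsection{Comparison with previous work}
Theorem \ref{thm:main} contains the main theorem of \cite{Fr}. Indeed, the field $k$ has at most one complex place, so $\Delta\gg60^d$ by \cite{Od}, and (3) gives $I_\Gamma(R)\le e^{CR}V\Delta^{-0.55}$. The geometric mean of this bound and (2), with weights $4/5$ and $1/5$, is at most $e^{CR}V^{0.91}\Delta^{-0.49}$. Finally $e^{CR}\ll\Delta^{0.04}$ when $R\le\eta d+O(1)$ with $\eta$ small.

For congruence subgroups of a fixed lattice, power savings go back to \cite{7Sam,FL}. Fr\k{a}czyk and Raimbault \cite{FR} extended the qualitative convergence in \cite{Fr} to lattices with torsion. For general semisimple groups, Fr\k{a}czyk, Hurtado and Raimbault bound the volume of the $\eta d$-thin part by $Ve^{-cd}$ \cite{FHR1} and prove Benjamini--Schramm convergence for all congruence lattices \cite{FHR2}. They conjecture in \cite{FHR2} that the $\beta\log V$-thin part has volume at most $V^{1-\alpha}$ for some $\alpha,\beta>0$. For closed hyperbolic surfaces and $3$-manifolds of large volume, Corollary \ref{cor:thin} gives this for every $\alpha<1/2$ and rules out $\alpha>1/2$. The density hypothesis was proved by Sarnak and Xue \cite{SX} for principal congruence subgroups of a fixed lattice. Fr\k{a}czyk, Harcos, Maga and Mili\'cevi\'c \cite{FHMM} proved it for fields of bounded degree and for subgroups that are of principal or Hecke type at each prime; they also treat products of rank one groups and the spectral aspect. Corollary \ref{cor:density} allows arbitrary congruence subgroups and growing degree.

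Several ingredients are borrowed. Sorting lattice elements by their trace is the method of \cite{SX}. Lemma \ref{lem:bilu} is a qualitative form of results in \cite{Fr}, and \eqref{eq:char} is the character bound of \cite{Fr}, which rests on an idea of Larsen. Lemma \ref{lem:box} is an arithmetic Clifford inequality in the spirit of \cite{Gr}; see also \cite{FHM}. The towers in Section \ref{sec:lower} are obtained by the method of Hajir, Maire and Ramakrishna \cite{HMR}. The idea of gaining a fixed power from their many small primes comes from OpenAI's counterexample to the unit distance conjecture \cite{Unit,Sa}.

\subsection{Outline of the paper}
Section \ref{sec:back} fixes the setting and Section \ref{sec:box} counts algebraic numbers in boxes. In Section \ref{sec:trace} we bound $I_\Gamma(R)$ by a sum, over traces $t$, of the density $\sigma(t)$ of the trace map on a coset of an open compact group. Section \ref{sec:local} is the core. We split $\sigma$ according to the conductor $\fc$ of its additive Fourier modes. The piece of conductor $\fc$ is $\fc$-periodic with small mean, and an operator norm estimate shows that it is pointwise at most about $1/\N\fc$. Operator norms are multiplicative over primes, so the open compact group need not be a product. In Section \ref{sec:proof} we balance these two bounds. Theorem \ref{thm:sharp} is proved in Section \ref{sec:lower} and the corollaries in Section \ref{sec:app}.

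\subsection{Notation}
\begin{itemize}
\item $\oo_k,\Ad,\Ad_f$ are the integers, adeles and finite adeles of $k$, and $\N$ is the absolute norm.
\item For a prime $\pp$ we put $q=\N\pp$. The number of primes with $q\le B$ is $\pi_k(B)\le Bd$.
\item The absolute values $|\cdot|_v$ are normalized so that the product formula holds.
\item Implied constants and constants called $C$ are absolute unless a dependence is indicated. They may change from line to line.
\item $P\preccurlyeq Q$ means that for every $\eps>0$ there is $B=B(\eps)$ with $P\le B^{1+\pi_k(B)}(Vx)^\eps Q$.
\item $P\lessapprox Q$ is the weaker statement that $P\le C_\eps^d(Vx)^\eps Q$ for every $\eps>0$.
\end{itemize}

\section{Background}\label{sec:back}

\subsection{Congruence lattices}\label{sec:cong}
We refer to \cite{MR} for the standard facts used here. An arithmetic lattice $\Gamma$ lies, up to conjugacy, in $A^\times/k^\times$ for a quaternion algebra $A$ over $k$. There is one infinite place $v_1$ with $A_{v_1}\simeq M(2,\K)$, and the other infinite places are real and ramified in $A$. A product over $v\neq v_1$ always runs over these other infinite places. The lattice is co-compact if and only if $A$ is a division algebra. We write $\tr,\nr$ for the reduced trace and norm, and a superscript $1$ for elements of norm one.

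Let $\Gamma^1$ be the preimage of $\Gamma$ in $A^1$. It lies in a maximal order $\OO$. We call $\Gamma$ a \textbf{congruence lattice} if $\Gamma^1$ contains a principal congruence subgroup of $\OO^1$. This is the definition used in Theorems \ref{thm:main} and \ref{thm:sharp}. It covers the congruence lattices of \cite{Fr}, and in particular all maximal arithmetic lattices. By strong approximation, the closure $K$ of $\Gamma^1$ in $A^1(\Ad_f)$ is then an open compact group with $\Gamma^1=A^1\cap K$.

Let $\Sigma$ be the set of primes $\pp$ at which $A$ ramifies or $\OO_\pp^1\not\subset K$. Then $K=K_\Sigma\times\prod_{\pp\notin\Sigma}\OO^1_\pp$. A $\Sigma$-ideal is an integral ideal whose prime factors lie in $\Sigma$.

Let $E$ be the image of $\nr\colon\Gamma\to k^\times/(k^\times)^2$. For each class in $E$ choose $\alpha\in A^\times$ lifting an element of $\Gamma$, with $a:=\nr\alpha$ in that class. Each $\alpha$ normalizes $K$, and $\Gamma$ is the union of the images of the $|E|$ cosets $\alpha\Gamma^1$. For $\pp\notin\Sigma$ we have $\alpha\in k_\pp^\times\OO_\pp^\times$. After scaling $\alpha$ we may therefore write
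$$(a)=\mathfrak a^2\fs,$$
with $\mathfrak a$ a fractional ideal prime to $\Sigma$ and $\fs$ a squarefree $\Sigma$-ideal. For $y\in\alpha\Gamma^1$ of trace $t$ put
$$\tau=t^2/a,\qquad \delta=\delta(t)=\tau-4.$$
The element $y^2/a\in\Gamma^1$ has trace $\tau-2$, so $\tau\in\oo_k$ and $t\in\mathfrak a\fs$. If the image of $y$ is conjugate into $\B(R)$, then
\begin{equation}\label{eq:box}
|\tau|_{v_1}\le16x,\qquad 0\le\tau\le4\ \text{ at every } v\ne v_1.
\end{equation}
In particular $|\N\delta|\ll4^dx$.

\subsection{Volume conventions}
We use the Haar measures on the $k_v$ that give mass $1$ to $\oo_\pp$, and Lebesgue measure on $\R$ and twice Lebesgue measure on $\CC$. The form $\tr(y\bar z)$ on $A$ has square discriminant. So there is a $k$-rational volume form $dy$ that induces the self-dual measure on every $A_v$. It gives mass $1$ to $M(2,\oo_\pp)$, and mass $1/q$ to an Iwahori order and to the maximal order of a division algebra.

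Let $\mu^a=|dy/d\nr|$ be the induced measure on $\{\nr y=a\}$. Thus $\mu^1$ is a Haar measure on $A_v^1$, and $\mu^a$ is $|a|_v$ times its translate. For $t^2\ne4a$ let $\nu_t=|dy/(d\nr\wedge d\tr)|$ be the induced measure on the $k_v$-points of the quadric
$$\mathbf Y_t=\{y:\nr y=a,\ \tr y=t\}.$$
Then $\mu^a=\int\nu_t\,dt$. The measures $\nu_t$ are invariant under conjugation and compatible with translation by scalars. Scaling by $z\in k_v^\times$ multiplies them by $|z|_v$. At $v\neq v_1$ the quadric is a sphere of mass $2\pi|t^2-4a|_v^{1/2}$, and $\mu^1(A_v^1)=4\pi^2$. At a prime, $\mu^1(\OO_\pp^1)$ is $1-q^{-2}$ if $A_\pp$ is split and $(q+1)/q^2$ otherwise. We put
$$\mu:=\mu^1(K_\Sigma)\le1.$$

\subsection{Co-volumes}
\begin{lemma}\label{lem:vol}
For every congruence lattice and every $\eps>0$:
\begin{enumerate}
\item $\prod_{\pp\in\Sigma}q\le6^d\mu^{-4}$;
\item $1\ll V|E|\,\mu\,(2\pi)^{2d}\Delta^{-3/2}\ll\zeta_k(2)$;
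\item $(\Delta/\mu)^{1-\eps}\le C_\eps^dV$, and each of $e^d,\Delta,\mu^{-1}$ is $\ll V^{C}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Order $\Sigma$. Let $K'_\pp$ be the projection to $\OO^1_\pp$ of the group of elements of $K_\Sigma$ that are trivial at all earlier primes. Define $K''_\pp$ in the same way using the later primes. Then
\begin{equation}\label{eq:chain}
\mu=\prod_{\pp\in\Sigma}\mu^1(K'_\pp)=\prod_{\pp\in\Sigma}\mu^1(K''_\pp),\qquad [K'_\pp,K''_\pp]\subset K.
\end{equation}
It suffices to show that one of $K'_\pp,K''_\pp$ has measure at most $q^{-1/2}$ when $q>3$. This is clear if $A_\pp$ is ramified. Otherwise one of the two groups is proper in $\SL(2,\oo_\pp)$, because this group is perfect. A non-trivial representation of $\SL(2,\oo_\pp)$ contains a non-trivial character of the upper unipotent group, and the orbit of that character under the diagonal torus has at least $(q-1)/2$ elements. Hence a proper open subgroup has index at least $(q+1)/2\ge q^{1/2}$.

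(2) This restates the fact that $A^1$ has Tamagawa number $1$ \cite{We}, since the image of $\Gamma^1$ has covolume $V|E|$.

(3) Classes in $E$ have even valuation outside $\Sigma$, so $|E|\le2^{d+|\Sigma|}|\mathrm{cl}(k)|$. Minkowski's bound gives $|\mathrm{cl}(k)|\le\zeta(1+\eps)^d\Delta^{(1+\eps)/2}$, and (1) gives $2^{|\Sigma|}\le C_\eps^d\mu^{-\eps}$. The first assertion now follows from (2). The second follows from the first and the bound $d\le C\log V+C$, valid for all arithmetic lattices in $G$ (\cite[Lemma 4.3]{CF}, \cite[\S3]{BGLS}).
\end{proof}

An ideal $\mathfrak m$ has at most $\pi_k(B)+\log\N\mathfrak m/\log B$ prime factors, and at most $d$ primes have any given norm. With Lemma \ref{lem:vol} this shows that, for each fixed $C$ and $\eps$,
\begin{equation}\label{eq:small}
C^{|\Sigma|}\preccurlyeq1,\qquad \sum_{\fc\ \Sigma\text{-ideal}}\N\fc^{-\eps}\preccurlyeq1,\qquad \zeta_k(1+\eps)\preccurlyeq1 .
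\end{equation}

\section{Algebraic numbers in boxes}\label{sec:box}

A box with radii $(r_v)$ is a subset $\prod_{v\mid\infty}\{|t-c_v|_v\le r_v\}$ of $k\otimes\R$. Its \textbf{size} relative to a fractional ideal $\fg$ is $Y=\prod_v r_v/\N\fg$. A non-zero element of $\fg$ has norm at least $\N\fg$. Cutting the box into small pieces, we see that it contains at most
\begin{equation}\label{eq:trivial}
C^d(1+Y)
\end{equation}
points of $\fg$. We need a finer bound. Put $\Theta(Y)=1+Y^{1/2}+Y\Delta^{-1/2}$.

\begin{lemma}\label{lem:box}
A box of size $Y$ contains at most $C_\eps^d\Delta^\eps\,\Theta(Y)$ points of any coset of $\fg$.
\end{lemma}

\begin{proof}
Taking differences, we may assume that the box is centred at $0$ and the coset is $\fg$. Let $P$ be the number of points. Let $\mathfrak d$ be the different, and let $P^*$ be the number of points of $\fg^{-1}\mathfrak d^{-1}$ in the centred box with radii $1/r_v$, which has size $\Delta/Y$. On each $k_v$ majorize the unit ball by a non-negative function whose Fourier transform is supported in the unit ball. Poisson summation gives
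\begin{equation}\label{eq:RR}
P\le C^d\,Y\Delta^{-1/2}P^*.
\end{equation}
Together with \eqref{eq:trivial}, this proves the lemma if $Y\ge\Delta$ or $P^*=1$, with the bound $C^dY\Delta^{-1/2}$. So assume $Y<\Delta$ and $P,P^*>1$.

Multiplying non-zero points $t,t^*$ of the two boxes gives $z\in\mathfrak d^{-1}$ with all $|z|_v\le1$. By the case $Y=\Delta$ there are at most $C^d\Delta^{1/2}$ such $z$. Fix one. The ideal $t\fg^{-1}$ divides $z\mathfrak d$, whose norm is at most $\Delta$, so there are at most $C_\eps^d\Delta^\eps$ choices of the ideal $(t)$. The integers $\lfloor\log(r_v/|t|_v)\rfloor$ are non-negative with sum at most $\log\Delta$, so there are at most $(1-e^{-\eps})^{-d}\Delta^\eps$ choices of them. Once these choices are made, $t$ lies in a box of size at most $e^d$ relative to $(t)$, and \eqref{eq:trivial} leaves $C^d$ possibilities. Hence $PP^*\le C_\eps^d\Delta^{1/2+2\eps}$, and \eqref{eq:RR} yields $P^2\le C_\eps^d\Delta^{2\eps}Y$.
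\end{proof}

Let $\mathcal C$ be the set of $\tau\in\oo_k$ that satisfy \eqref{eq:box} and have the form $\tau=2+\lambda+\lambda^{-1}$ with $\lambda$ not a root of unity. We include a short proof of the following result of \cite{Fr}.

\begin{lemma}\label{lem:bilu}
Let $\eps>0$, let $B\ge2$ be an integer and suppose $\tau\in\mathcal C$. Then each of $\pi_k(B)$, $\log|\mathcal C|$ and $\sum_{v\ne v_1}\log|\tau-4|_v$ is at most $\eps d+C_{\eps,B}R$.
\end{lemma}

\begin{proof}
All three quantities are at most $C_B(d+R)$, the second by \eqref{eq:trivial}. So it is enough to show that they are at most $o(d)$ along any sequence with $R/d\to0$. The units $\lambda$ have Weil height $O(R/d)$. Bilu's theorem \cite{Bi} states that the conjugates of non-zero algebraic numbers, not roots of unity, with heights tending to $0$ equidistribute on the unit circle. The function $\log|1-z|$ is upper semicontinuous with mean zero on the circle. Therefore $\sum_{v\neq v_1}\log|\lambda^M+\lambda^{-M}-2|_v\le o(d)$ for each fixed $M\ge1$. The case $M=1$ handles the third quantity. For $M=(B^2)!$ every prime of norm at most $B$ divides $\lambda^M+\lambda^{-M}-2\ne0$, which handles the first.

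For $\tau,\tau'\in\mathcal C$ we have $(\tau-2)(\tau'-2)=\sum\lambda^{\pm1}\lambda'^{\pm1}$. By Bilu's theorem the vectors $(\tau-2)_{v\neq v_1}$ have squared length $(2+o(1))d$, and two of them have inner product $o(d)$ unless $\lambda\lambda'$ or $\lambda/\lambda'$ is a root of unity. Such a root has degree at most $4d$, so each $\tau$ has only $d^{O(1)}$ exceptional partners. A family of unit vectors in $\R^d$ with inner products $o(1)$ has $e^{o(d)}$ members \cite{KL}. Thus $|\mathcal C|\le e^{o(d)}$.
\end{proof}

\section{Trace formula for congruence lattices}\label{sec:trace}

For each representative $\alpha$ put
$$\sigma(t):=\nu_t(\alpha K_\Sigma),$$
where $\nu_t$ is the product measure on $\prod_{\pp\in\Sigma}\mathbf Y_t(k_\pp)$. Let $\mathcal T_\alpha$ be the set of $t\in\mathfrak a\fs$ that satisfy \eqref{eq:box} and $\delta\ne0$.

\begin{lemma}\label{lem:trace}
For every congruence lattice,
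$$\frac{I_\Gamma(R)}V\preccurlyeq\frac{(2\pi)^dx^{1/2}}{\Delta}\sum_\alpha\N\fs^{1/2}\sum_{t\in\mathcal T_\alpha,\ \tau\in\mathcal C}\sigma(t)\prod_{v\ne v_1}|\delta|_v^{1/2}.$$
If $\Gamma$ is co-compact, the same holds for $I^*_\Gamma(R)$ once the condition $\tau\in\mathcal C$ is dropped.
\end{lemma}

\begin{proof}
This is the usual unfolding behind Siegel's mass formula. Fix $\alpha$ and the trace $t$ of a contributing element $y\in\alpha\Gamma^1$. The algebra $L=k[y]$ is a field. This is clear if $A$ is a division algebra. Otherwise $k$ is $\Q$ or imaginary quadratic, and the ratio of the eigenvalues of $y$, a unit of infinite order, is not in $k$. Let $\chi$ be the quadratic character of $L/k$.

Let $\Phi$ be the function on $\mathbf Y_t(\Ad)$ which is the product of $\mathbf 1_{\B(R)}$ at $v_1$, of $1$ at $v\neq v_1$, and of $\mathbf 1_{\alpha K}$. It is invariant under conjugation by $K$. By strong approximation, the contribution of $(\alpha,t)$ to $I_\Gamma(R)/V$ is at most
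$$\int_{A^1\bs A^1(\Ad)}\sum_{y\in\mathbf Y_t(k)}\Phi(g^{-1}yg)\,dg,$$
where $dg$ is the Tamagawa measure, of total mass $1$. The stabilizers are isomorphic to the torus $L^1$, whose Tamagawa number is $2$ \cite{We}. The $A^1$-orbits in $\mathbf Y_t(k)$ are distinguished by classes in $k^\times/\N_{L/k}L^\times$. By Hasse's norm theorem, distinct orbits lie in distinct $A^1(\Ad)$-orbits. Unfolding therefore bounds the integral by
\begin{equation}\label{eq:siegel}
2\Delta^{-1}L(1,\chi)\int_{\mathbf Y_t(\Ad)}\Phi\ \prod_{v\mid\infty}d\nu_t\prod_\pp\Bigl(1-\frac{\chi(\pp)}q\Bigr)d\nu_t .
\end{equation}

We estimate the factors. A place $v\ne v_1$ gives $2\pi|a\delta|_v^{1/2}$. At $v_1$ the entries of $y$ have normalized absolute value $O(|a|_{v_1}^{1/2}x^{1/2})$. After scaling, we need the measure $du\,dw/|w|_{v_1}$ of the part of a quadric $u^2+ww'=c$ in the unit polydisc. It is $\ll\int_{|u|\le1}\log^+(1/|u^2-c|)\,du\ll1$, uniformly in $c$. So $v_1$ gives $O(|a|_{v_1}^{1/2}x^{1/2})$.

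The primes of $\Sigma$ give at most $2^{|\Sigma|}\sigma(t)$. If $\pp\notin\Sigma$ and $\pp\nmid\delta$, the rescaled quadric is smooth modulo $\pp$ with $q^2+\chi(\pp)q$ points, so $\pp$ gives $|a|_\pp^{1/2}(1-q^{-2})$. If $\pp\notin\Sigma$ divides $\delta$, it gives at most $6|a|_\pp^{1/2}$, by \eqref{eq:strata} below. The product of these factors $6$ is $\preccurlyeq1$, and $\prod_{v\notin\Sigma}|a|_v=\N\fs$.

Finally, the discriminant of $L/k$ divides $\delta\fs$, which is the discriminant of the order $\oo_k+\mathfrak a^{-1}y$. The Phragm\'en--Lindel\"of principle for the completed $L$-function in the strip $-\eps\le\Re s\le1+\eps$ gives $L(1,\chi)\le(C^d\Delta|\N\delta|\N\fs)^\eps\zeta_k(1+\eps)$. By Lemma \ref{lem:vol} and \eqref{eq:small}, $L(1,\chi)\preccurlyeq1$. Inserting all this in \eqref{eq:siegel} proves the lemma.
\end{proof}

\section{Non-Archimedean estimates}\label{sec:local}

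Fix $\alpha$. Put $m:=\mu^a(\alpha K_\Sigma)=\mu/\N\fs$, and for $t\in\mathcal T_\alpha$ put $b(t):=\prod_{\pp\in\Sigma}|\delta|_\pp^{-1}$.

\begin{proposition}\label{prop:local}
There are functions $\sigma_\fc$ on $\oo_k/\fc$, indexed by the $\Sigma$-ideals, with
$$\sum_{t\bmod\fc}|\sigma_\fc(t)|\le2^{|\Sigma|}m\,\N\fc,$$
such that the following holds for all $t\in\mathcal T_\alpha$.
\begin{enumerate}
\item $\sigma(t)=\sum_\fc\sigma_\fc(t)$ and $|\sigma_\fc(t)|\le C^{|\Sigma|}\,b(t)/\N\fc$.
\item $\sigma(t)\le C^{|\Sigma|}\,m^{1/2}b(t)^{1/2}$.
\item $\sigma(t)\le C_\eps^{d+|\Sigma|}\,m^{1/2-\eps}b(t)^{1/4+\eps}$.
\end{enumerate}
\end{proposition}

We first deduce this from two local lemmas, and then prove the lemmas.

\subsection{Proof of Proposition \ref{prop:local}}
Fix $\pp\in\Sigma$ and write $F=k_\pp$, $\oo=\oo_\pp$. Let $\varpi$ be a uniformizer and $\psi$ an additive character of $F$ with conductor $\oo$. Since $\alpha^2/a\in K$, the element $\alpha$ and the projection of $K$ generate a subgroup of $A_\pp^\times$ that is compact modulo the centre. In the split case it fixes a vertex of the tree if $\ord a=0$, and it stabilizes an edge if $\ord a=1$. So it normalizes an order $\cR$ of one of the following kinds:
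\begin{itemize}
\item $\cR\simeq M(2,\oo)$, with $\ord a=0$;
\item $\cR$ is an Iwahori order, with $\ord a=1$;
\item $\cR$ is the maximal order of the division algebra, with $\ord a\in\{0,1\}$.
\end{itemize}
The projection of $K$ lies in $\cR^1$. The radical $\PP$ of $\cR$ satisfies $\PP^e=\pp\cR$, with $e=1$ in the first case and $e=2$ in the others. Put $U_0=\cR^1$ and $U_j=\cR^1\cap(1+\PP^j)$ for $j\ge1$. Let $\mathcal N$ be the normalizer of $\cR$ modulo $\varpi^\Z$, a compact group. The set $\Omega:=\alpha\cR^1\subset\cR$ is stable under conjugation by $\mathcal N$.

For $t\in\oo$ define functions on $\oo$ by $\kappa_{t,0}=1$ and
$$\kappa_{t,n}(t')=\int_{|\xi|=q^n}\psi(\xi(t'-t))\,d\xi=q^n\mathbf 1_{t+\pp^n}(t')-q^{n-1}\mathbf 1_{t+\pp^{n-1}}(t')\qquad(n\ge1).$$
Give $\Omega$ the translate of $\mu^1$, and define $T_{t,n}\colon L^2(\Omega)\to L^2(\cR^1)$ by
$$T_{t,n}\phi(u)=\int_\Omega\kappa_{t,n}(\tr y)\,\phi(uy)\,d\mu^a(y).$$
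In both lemmas $\delta=t^2/a-4$ is a non-zero element of $\oo$, and the constants are absolute.

\begin{lemma}\label{lem:op}
We have $\|T_{t,n}\|\ll q^{-n}|\delta|^{-1}$ for all $n\ge0$.
\end{lemma}

\begin{lemma}\label{lem:conv}
Suppose that $|\delta|<|4|$ and that $\beta\in\Omega$ normalizes an open subgroup $J\subset\cR^1$. Then
$$\nu_t(\beta J)^2\ll|4\delta|^{-1/2}\mu^1(J)\bigl(1+\ord(4\delta)+\log_q(1/\mu^1(J))\bigr).$$
\end{lemma}

For $\fc=\prod\pp^{n_\pp}$ set
$$\sigma_\fc(t)=\int_{\alpha K_\Sigma}\prod_{\pp\in\Sigma}\kappa_{t,n_\pp}(\tr y_\pp)\,d\mu^a(y).$$
The bound on $\sum_t|\sigma_\fc(t)|$ is immediate. The sum of $\sigma_\fc(t)$ over the divisors $\fc$ of $\fc_0$ is the mean of $\sigma$ over the class of $t$ modulo $\fc_0$. Near $t$, the function $\sigma$ is a finite sum of products of locally constant functions of the $t_\pp$, because $(\nr,\tr)$ is a submersion where $\delta\neq0$. So $\sigma(t)=\sum_\fc\sigma_\fc(t)$, with finitely many non-zero terms. Since $\alpha$ normalizes $K_\Sigma$,
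$$\mu\,\sigma_\fc(t)=\Bigl\langle\Bigl(\bigotimes_{\pp\in\Sigma}T_{t,n_\pp}\Bigr)\mathbf 1_{\alpha K_\Sigma},\mathbf 1_{K_\Sigma}\Bigr\rangle .$$
Both indicator functions have norm $\mu^{1/2}$, so Lemma \ref{lem:op} gives (1).

The same argument at a single prime applies to any coset $\beta J$ with $\beta\in\Omega$ normalizing $J$. With $m_J=\mu^a(\beta J)$ it gives
\begin{equation}\label{eq:localhalf}
\nu_t(\beta J)\ll\sum_{n\ge0}\min(m_Jq^n,\ q^{-n}|\delta|^{-1})\ll m_J^{1/2}|\delta|^{-1/2}.
\end{equation}
Now integrate over $\alpha K_\Sigma$ one prime at a time. When the earlier coordinates are fixed, the coordinate at $\pp$ is confined to a coset $\beta K'_\pp$ with $\beta$ normalizing $K'_\pp$. Therefore
$$\sigma(t)\le\prod_{\pp\in\Sigma}\sup_\beta\nu_t(\beta K'_\pp),\qquad m=\prod_{\pp\in\Sigma}m_{K'_\pp},$$
by \eqref{eq:chain}, and (2) follows from \eqref{eq:localhalf}. Using \eqref{eq:localhalf} if $|\delta|\ge|4|$ and Lemma \ref{lem:conv} otherwise, we get $\nu_t(\beta J)\ll_\eps|2|^{-1}m_J^{1/2-\eps}|\delta|^{-1/4-\eps}$ in all cases. Since $\prod_\pp|2|_\pp^{-1}=2^d$, this proves (3).\qed

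\subsection{Measures of conjugacy classes}
For $s\ge0$ let $\Omega_s$ be the set of $y\in\Omega$ that lie in $\oo+\PP^s$ but not in $\oo+\PP^{s+1}$. If $\ord a=1$, then $\Omega=\Omega_1\subset\PP$. An element of $\Omega_s$ of trace $t'$ satisfies $e\ord(t'^2-4a)\ge2s$. We claim that, whenever $t'^2\neq4a$,
\begin{equation}\label{eq:strata}
\nu_{t'}(\Omega_s)\le2q^{1-e-\lfloor s/e\rfloor},\qquad\text{and hence}\qquad\nu_{t'}(\Omega)\le4q^{1-e}.
\end{equation}
Indeed, if $y\in z+\PP^s$ with $z\in\oo$, then $z$ is within $q^{-s/e}$ of the eigenvalues of $y$. So one $z$ serves for all $y\in\Omega_s$ of trace $t'$. Replacing $y$ by $\varpi^{-\lfloor s/e\rfloor}(y-z)$ multiplies the measure by $q^{\lfloor s/e\rfloor}$ and leads to one of two situations.

In the first, $y\in\cR$ is not scalar modulo $\PP$. There $(\nr,\tr)\colon\cR\to\oo^2$ has surjective differential modulo $\pp$. In the second, $e=2$ and $y$ generates $\PP$. There the same is true of $\varpi^{-1}(\nr,\tr)\colon\PP\to\oo^2$. In both situations the reduced fibre is a quadric in an affine $3$-space, so it has at most $2q^2$ points. By Hensel's lemma the measure is at most $2\,\mathrm{vol}(\cR)$, respectively $2q^2\,\mathrm{vol}(\PP)$. Both equal $2q^{1-e}$.

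\subsection{Character bounds}
Let $\rho$ be an irreducible representation of $\mathcal N$ with character $\chi_\rho$. For regular $y\in\mathcal N$ write $\delta_y=\tr(y)^2/\nr(y)-4$. Then
\begin{equation}\label{eq:char}
|\chi_\rho(y)|\le8|\delta_y|^{-1}.
\end{equation}
We recall the argument from \cite{Fr}. Let $S$ be the part of $\mathcal N$ coming from $F[y]^\times$, with its probability Haar measure. Weyl's integration formula and $\|\chi_\rho\|_2=1$ give $\int_S|\delta_u||\chi_\rho(u)|^2du\le2$. As $|\delta_u|=|1-u/\bar u|^2$, the $u\in S$ with $|\delta_u|<|\delta_y|$ form an open subgroup not containing $y$. Choose a character $\vartheta$ of $S$, trivial on this subgroup, with $|1-\vartheta(y)|\ge1$. The Fourier coefficients $c_i$ of $(1-\vartheta)\chi_\rho|_S$ are integers. Hence $|\chi_\rho(y)|\le\sum|c_i|\le\sum c_i^2\le8|\delta_y|^{-1}$.

Let $l\ge0$ be minimal such that $\rho$ is trivial on $U_l$. Then
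\begin{equation}\label{eq:dim}
\dim\rho\gg q^{\lfloor l/e\rfloor}.
\end{equation}
For $l\ge1$, no twist of $\rho$ by a character of the norm is trivial on $\cR^\times\cap(1+\PP^{l-1})$. For such representations one has $\dim\rho\ge(q-1)q^{l-1}$ in the case of $\GL(2,\oo)$ \cite[Lemma 4.4]{HS}, and $\dim\rho\ge q^{\lfloor l/2\rfloor}$ in the case of the division algebra \cite[Proposition 6.5]{Ca}. Both bounds hold in every residue characteristic.

In the Iwahori case let $r=\lfloor l/2\rfloor\ge1$. We claim that $\rho$ is non-trivial on $\SL(2,\oo)\cap(1+\pp^rM(2,\oo))$. For odd $l$ this group contains $U_{l-1}$. For even $l$, the quotient $U_{l-1}/U_l$ is generated by the lower unipotent matrices with entry in $\pp^r$ and their $\mathcal N$-conjugates. This proves the claim. Inducing $\rho|_{\cR^\times}$ to $\GL(2,\oo)$ now gives $(q+1)\dim\rho\ge(q-1)q^r$, which is \eqref{eq:dim}.

\subsection{Proof of Lemma \ref{lem:op}}
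Write $\kappa=\kappa_{t,n}$, so that $\int_\oo|\kappa|\le2$. By \eqref{eq:strata}, $\|T_{t,n}\|\ll q^{1-e}$. This suffices if $n\le\ord\delta+e-1$, so we assume $n\ge\ord\delta+e$.

The measure $\kappa(\tr y)\,d\mu^a(y)$ on $\Omega\subset\mathcal N$ is conjugation invariant. Right convolution by it on $L^2(\mathcal N)$ acts between cosets of $\cR^1$ by copies of $T_{t,n}$, so it has the same norm. By Schur's lemma, this norm is the supremum over $\rho$ of the absolute value of
\begin{equation}\label{eq:scalar}
\sum_{s\ge0}\int_\oo\kappa(t')\,\omega_s(t')\,dt',\qquad\omega_s(t'):=\frac1{\dim\rho}\int_{\Omega_s}\chi_\rho\,d\nu_{t'} .
\end{equation}
Combining \eqref{eq:strata}, \eqref{eq:char} and \eqref{eq:dim} we obtain
\begin{equation}\label{eq:omega}
|\omega_s(t')|\ll|\delta(t')|^{-1}q^{-\lceil(s+l)/e\rceil}.
\end{equation}

\textbf{Claim.} Put $j=e(n-1)-s$. If $j\ge l$ and $j>s-\ord a$, then the term $s$ of \eqref{eq:scalar} vanishes.

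The set $\Omega_s$ and the function $\chi_\rho$ are right $U_j$-invariant. So it is enough to show that $\int_{U_j}\psi(\xi\tr(yu))\,du=0$ for $y\in\Omega_s$ and $|\xi|=q^n$. Write $u=1+w$ and $y=z+y'$ with $z\in\oo$, $y'\in\PP^s$, taking $z=0$ if $\ord a=1$. If $\ord a=0$, then $j>s$ and $j\equiv s\pmod e$, so $2j\ge en$ and $\tr w=-\nr w\in\pp^n$. In either case
$$\psi(\xi\tr(yu))=\psi(\xi\tr y)\,\psi(\xi\tr(y'w)).$$
The trace pairs $\PP^s/\PP^{s+1}$ and $\PP^j/\PP^{j+1}$ perfectly into $\pp^{n-1}/\pp^n$, so the last factor is a character of $U_j$. Since $\nr(1+\PP^{j+1})=1+\tr\PP^{j+1}$, the image of $U_j$ in $\PP^j/\PP^{j+1}$ is the trace zero hyperplane if $e\mid j$, and everything otherwise. The annihilator of this image consists of scalars, while $y'\notin\oo+\PP^{s+1}$. The character is therefore non-trivial, and the claim follows.

\textbf{Case $n\ge\ord\delta+2$.} On the support $t+\pp^{n-1}$ of $\kappa$ we have $|\delta(t')|=|\delta|$; when $\ord a=1$ this uses $t\in\pp$. Every $s$ that contributes satisfies $2s\le e(\ord\delta+\ord a)$, whence $j>s-\ord a$. By the claim, only the $s$ with $j<l$ survive. For these $\lceil(s+l)/e\rceil\ge n$, and summing \eqref{eq:omega} gives $O(q^{-n}|\delta|^{-1})$.

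\textbf{Case $e=1$, $n=\ord\delta+1$.} We need the bound $O(1/q)$. By \eqref{eq:strata} the terms $s\ge1$ satisfy it. By the claim the term $s=0$ vanishes unless $l\ge n$ or $(n,l)=(1,0)$.

Suppose $l\ge n$. Then $\omega_0(t')\ll1/q$ wherever $|\delta(t')|=|\delta|$, by \eqref{eq:omega}. The function $\delta(t+\varpi^{n-1}z)/\delta$ is a quadratic polynomial in $z$ over $\oo$ with constant term $1$. So $|\delta(t')|=|\delta|$ on the support of $\kappa$ outside at most two classes modulo $\pp^n$, neither of which contains $t$. On these classes $|\kappa|=q^{n-1}$ and $\omega_0\ll1$, so they contribute $O(1/q)$.

If $(n,l)=(1,0)$, then $\chi_\rho$ is constant on $\Omega$. There are $q^2+O(q)$ non-scalar matrices over $\oo/\pp$ with a given characteristic polynomial, so $\omega_0$ is constant up to $O(1/q)$. Since $\int\kappa=0$, we are done.\qed

\subsection{Proof of Lemma \ref{lem:conv}}
Here $|t^2/a|=|4|$, so $a$ is a unit and $|t|=|2|$. Let $S=\beta J\cap\mathbf Y_t(F)$, and write $D(g)=\tr(g)^2-4\nr g$. The product set $S\cdot S$ lies in $\beta^2J$, which has measure $\mu^1(J)$. We show that multiplication cannot compress $S\times S$ much.

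The symmetric kernel $D(yy')=\tr(yy')^2-4a^2$ on $S\times S$ has rank at most $11$. On the diagonal it equals $t^2(t^2-4a)$, of absolute value $|4\delta|$. For any $12$ points of $S$ the corresponding determinant vanishes. By the ultrametric inequality, some two of the points satisfy $|D(yy')|\ge|4\delta|$. Choosing the points independently at random, we see that such pairs have measure at least $\nu_t(S)^2/66$. Hence
\begin{equation}\label{eq:pairs}
\nu_t(S)^2\le66\int_{g\in\beta^2J,\ |D(g)|\ge|4\delta|}r(g)\,d\mu^{a^2}(g),
\end{equation}
where $r$ is the density of the convolution of $\nu_t|_\Omega$ with itself.

The number $r(g)$ is the fibre measure of the conic of $y\in\cR$ with $\nr y=a$, $\tr y=t$ and $\tr(\bar yg)=at$. Put $L=F[g]$ and write $y=y_0+w$ with $y_0\in L$, $w\in L^\perp$. The two linear equations have Jacobian $|D(g)|^{1/2}$ and force $y_0=t(g+a)/(\tr g+2a)$. So $|D(g)|^{1/2}r(g)$ is the measure $|dw/d\nr|$ of a subset of
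$$\{w\in L^\perp:\nr w=c\},\qquad c=a\,\frac{\tr g+2a-t^2}{\tr g+2a},$$
with $dw$ self-dual. We may ignore the null set $c=0$. If $L$ is a field, this conic has total measure at most that of $L^1$, which is at most $2$.

If $L$ is split, then $\cR\simeq M(2,\oo)$. Let $g_1,g_2\in\oo$ be the eigenvalues of $g$. Write $w=z_+w_++z_-w_-$, where $w_\pm$ are primitive vectors of $\cR$ spanning the isotropic lines of $L^\perp$. The measure is $dz_+/|z_+|$. The elements $(g-g_2)y(g-g_1)$ and $(g-g_1)y(g-g_2)$ of $\cR$ equal $-D(g)z_\pm w_\pm$, so $|z_\pm|\le|D(g)|^{-1}$. Also $|z_+z_-|\ge|c|$. Thus $\ord z_+$ takes at most $1+\ord c+2\ord D(g)$ values.

In all cases, on the domain of \eqref{eq:pairs},
$$r(g)\ll|4\delta|^{-1/2}\bigl(1+\ord(4\delta)+\ord(\tr g+2a-t^2)\bigr).$$
By \eqref{eq:strata}, with $a^2$ in place of $a$, the trace has bounded density. So the integral of $\ord(\tr g+2a-t^2)$ over $\beta^2J$ is
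$$\ll\sum_{n\ge1}\min(\mu^1(J),q^{-n})\ll\mu^1(J)\bigl(1+\log_q(1/\mu^1(J))\bigr).$$
Substituting in \eqref{eq:pairs} proves the lemma.\qed

\section{Proof of the main estimate}\label{sec:proof}

\subsection{The sum over traces}
Fix $\alpha$ and put $X=x^{1/2}$, $Z=X\,\N\fs^{-1/2}$. We show that
\begin{equation}\label{eq:goal}
\sum_{t\in\mathcal T_\alpha}\sigma(t)\lessapprox(mX)^{1/2}+\mu Z\Delta^{-1/2}.
\end{equation}
By \eqref{eq:box}, $\mathcal T_\alpha$ lies in a box of size at most $C^dZ\,\N\fs$ relative to $\mathfrak a$. By Lemma \ref{lem:box}, a residue class modulo a $\Sigma$-ideal $\fc$ contains
\begin{equation}\label{eq:class}
\lessapprox\Theta(Z\,\N\fs/\N\fc)
\end{equation}
elements of $\mathcal T_\alpha$.

Partition $\mathcal T_\alpha$ into sets $\mathcal T(\fb)$ according to the $\Sigma$-part $\fb$ of $(\delta)$, and put $b=\N\fb\ll4^dX^2$. By \eqref{eq:small} there are $\lessapprox1$ such sets, so we may treat them one at a time.

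The set $\mathcal T(\fb)$ meets $\lessapprox1$ classes modulo $\fb\fs$. To see this, fix $\pp\in\Sigma$ and put $r=\ord(\fb\fs)=\ord(t^2-4a)$. It suffices to show that $t$ lies in at most $2|4|_\pp^{-1}$ classes modulo $\pp^r$. If $1\le r\le\ord4+1$, this holds because $t$ takes at most two values modulo $\pp$. If $r$ is larger, then $\ord a=0$ and $\ord t=\ord2$. For two such $t,t'$, one of $t\pm t'$ has valuation at most $\ord4$, so the other has valuation at least $r-\ord4$. This proves the assertion, and \eqref{eq:class} gives
$$|\mathcal T(\fb)|\lessapprox\Theta(Z/b).$$

\textbf{Case $Z/b\le\Delta$.} Here $\Theta(Z/b)\ll1+(Z/b)^{1/2}$. Proposition \ref{prop:local}(3) gives
$$\sum_{t\in\mathcal T(\fb)}\sigma(t)\lessapprox m^{1/2}\bigl(b^{1/4}+Z^{1/2}b^{-1/4}\bigr)\lessapprox(mX)^{1/2}.$$

\textbf{Case $Z/b>\Delta$.} Here $\Theta(Z/b)\ll Zb^{-1}\Delta^{-1/2}$. Put $S_\fc=\sum_{t\in\mathcal T(\fb)}|\sigma_\fc(t)|$ and $c=\N\fc$. The pointwise bound of Proposition \ref{prop:local}(1) gives
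\begin{equation}\label{eq:S1}
S_\fc\lessapprox Z\Delta^{-1/2}c^{-1}.
\end{equation}
The bound on $\sum_{t\bmod\fc}|\sigma_\fc(t)|$, combined with \eqref{eq:class} and $m\,\N\fs=\mu$, gives
\begin{equation}\label{eq:S2}
S_\fc\lessapprox mc\,\Theta(Z\,\N\fs/c)=mc+(mZ)^{1/2}(\mu c)^{1/2}+\mu Z\Delta^{-1/2}.
\end{equation}
By \eqref{eq:S1} and \eqref{eq:small}, the ideals with $c>1/\mu$ contribute $\lessapprox\mu Z\Delta^{-1/2}$ in total. There are $\lessapprox1$ ideals with $c\le1/\mu$. For each of them \eqref{eq:S1} and \eqref{eq:S2} yield
$$S_\fc\lessapprox\min(mc,X/c)+(mX)^{1/2}+\mu Z\Delta^{-1/2},$$
and $\min(mc,X/c)\le(mX)^{1/2}$. This proves \eqref{eq:goal}.

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{thm:main}]
(1) Insert \eqref{eq:goal} in Lemma \ref{lem:trace}, using $|\delta|_v\le4$ for $v\ne v_1$. There are $|E|$ representatives $\alpha$, and $V|E|\lessapprox\Delta^{3/2}/\mu$ by Lemma \ref{lem:vol}(2). So
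$$I_\Gamma(R)\lessapprox\frac{V|E|X}\Delta\bigl((\mu X)^{1/2}+\mu X\Delta^{-1/2}\bigr)\lessapprox(\Delta/\mu)^{1/2}X^{3/2}+X^2 .$$
By Lemma \ref{lem:vol}(3), $\Delta/\mu\lessapprox V$. The same argument applies to $I^*_\Gamma(R)$ when $\Gamma$ is co-compact.

(2) If $\mathcal C$ is empty, then $I_\Gamma(R)=0$. Otherwise Lemmas \ref{lem:bilu} and \ref{lem:vol}(3) show that $P\preccurlyeq Q$ implies $P\le e^{C_\eps R}V^\eps Q$ for every $\eps>0$. They also show that $|\mathcal C|$, $\prod_{v\ne v_1}|\delta|_v$ and $b(t)\le|\N\delta|$ are at most $e^{C_\eps R}V^\eps$ when $\tau\in\mathcal C$. Such a $\tau$ is non-zero, so it determines $\alpha$, and it determines $t$ up to sign. Proposition \ref{prop:local}(2) gives $\N\fs^{1/2}\sigma(t)\preccurlyeq(\mu\,b(t))^{1/2}$. Lemma \ref{lem:trace} now becomes
\begin{equation}\label{eq:final}
I_\Gamma(R)\le e^{C_\eps R}\,V^{1+\eps}(2\pi)^d\Delta^{-1}\mu^{1/2}.
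\end{equation}
By Lemma \ref{lem:vol}(2) and \eqref{eq:small}, $\mu\preccurlyeq\Delta^{3/2}(2\pi)^{-2d}V^{-1}$. This proves (2).

(3) Lemma \ref{lem:vol}(2) also gives $V\ll\Delta^{3/2}/\mu$, so $V^\eps\mu^{1/2}\ll\Delta^{3\eps/2}$ for $\eps\le1/2$. For congruence lattices (3) thus follows from \eqref{eq:final}. The ratio $I_\Gamma(R)/V$ does not increase on passing to a subgroup of finite index, and every arithmetic lattice lies in a maximal one, which is a congruence lattice.
\end{proof}

\section{Lower bounds}\label{sec:lower}

We prove Theorem \ref{thm:sharp}. In each example $\Gamma$ is a subgroup of the image $\Gamma_0$ of $\OO^1$ for a maximal order $\OO$, and indices are computed by strong approximation. For $\gamma\in\Gamma_0$ let $\fix(\gamma)$ be the number of cosets $\Gamma g\subset\Gamma_0$ with $g\gamma g^{-1}\in\Gamma$, and let $\ell(\gamma)$ be the translation length. The $\Gamma_0$-conjugates of $\gamma$ contribute to the trace formula of $\Gamma$, with test function $\mathbf 1_{\B(R)}$, the amount
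\begin{equation}\label{eq:fix}
\fix(\gamma)\,\Vol\bigl(\Gamma_{0,\gamma}\bs\{z\in\HH:\mathrm{dist}(z,\gamma z)\le R\}\bigr).
\end{equation}

\subsection{A fixed commensurability class}\label{sec:fixed}
Let $k=\Q$ if $\K=\R$ and $k=\Q(\sqrt{-7})$ if $\K=\CC$. Let $A$ be the base change to $k$ of the rational quaternion algebra of discriminant $6$. It is a division algebra, since $2$ splits in $\Q(\sqrt{-7})$. It contains $\Q(\sqrt5)$, so we can choose $\OO$ containing $\varphi=(1+\sqrt5)/2$. Put $\beta=\varphi^2\in\OO^1$.

Let $i$ be a multiple of $5$ and let $j>3$ be a prime not dividing $i$. Put $N=F_{2i}$ and $M=L_j$, a Fibonacci and a Lucas number. We use the identities
$$\beta^i=F_{2i}\beta-F_{2i-2},\qquad\beta^j-1=\varphi^jL_j,\qquad L_j^2=5F_j^2-4 .$$
The first shows that $\gamma=\beta^i$ is scalar modulo $N$. The number $M$ is odd and divides $F_{2j}$, so it is prime to $N$. By the third identity, $5$ is a non-zero square modulo each prime factor of $M$; in particular $3\nmid M$. So we can identify $\OO/M\OO$ with a matrix ring in which $\beta$ is diagonal. By the second identity its order there divides $j$.

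Let $\Gamma$ be the image of the group of $g\in\OO^1$ that are scalar modulo $N$ and, modulo $M$, are upper triangular with diagonal part a power of $\beta$. It is torsion-free, because $5\mid N$ while a non-central torsion element has $\tr^2-4\in\{-3,-4\}$. We have $g\gamma g^{-1}\in\Gamma$ whenever $g$ is upper triangular modulo $M$. As $j\ll\log M$,
$$V=(N^3M^2)^{h+o(1)},\qquad\fix(\gamma)\ge(N^3M)^{h-o(1)}.$$
Take $R=\ell(\gamma)+1$, so that $x\asymp N^{2h}$. Then $\fix(\gamma)\ge V^{1/2-o(1)}x^{3/4}$.

Fix a small ball, within distance $1/2$ of the axis of $\beta$, that embeds in $\Gamma_0\bs\HH$. At least $\fix(\gamma)$ of its disjoint lifts to $\Gamma\bs\HH$ lie in the $R$-thin part. Hence
\begin{equation}\label{eq:thinlower}
I_\Gamma(R)\ge\Vol((\Gamma\bs\HH)_{\le R})\ge V^{1/2-o(1)}x^{3/4}.
\end{equation}
The ratio $\log x/\log V$ is $2\log N/(3\log N+2\log M)+o(1)$, which can be made to tend to any $\theta\in[0,2/3]$. Keeping $i=5$ keeps $R$ constant. This proves Theorem \ref{thm:sharp}(1).

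\subsection{Fields with many small primes}
Let $n$ be a large integer, fixed while $d\to\infty$. Let $r=\lceil3\sqrt n\rceil$, and consider the maximal totally real pro-$2$ extension of $\Q$ unramified outside the first $r$ primes that are $1$ modulo $8$. Its Galois group has $r$ generators and at most $r$ relations \cite[Theorems 11.5 and 11.8]{Ko}. Choose $n$ primes $p\equiv5\pmod8$ in $(100,n^2)$ and impose the relations $\mathrm{Frob}_p^2=1$. Since $r+n<r^2/4$, the quotient is infinite by the Golod--Shafarevich theorem.

All ramification is tame, so we obtain totally real Galois fields $k$ of even degree $d\to\infty$ with
\begin{equation}\label{eq:disc}
\log\Delta\ll d\sqrt n\log n.
\end{equation}
At least half of the chosen $p$ have the same residue degree $f\in\{1,2\}$ in $k$. Among the primes above these, set one prime $\pp_0$ aside and let $\mathcal Q$ be the set of the others. Then $nd/5\le|\mathcal Q|\le nd$. For $\pp\in\mathcal Q$ we have $100<q\le n^4$, and $2^{f+1}$ exactly divides $q-1$.

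Let $i$ be $2^{f-1}$ times the odd part of $(n^4)!$. Then $z^i$ has order $4$ for every non-square $z$ modulo a prime of $\mathcal Q$. For $t\in\oo_k$, let $\mathcal Q_t$ be the set of $\pp\in\mathcal Q$ such that $t\equiv z+z^{-1}$ for some non-square $z$ modulo $\pp$. Let $u=u(t)$ be the value at $t$ of the integral polynomial defined by $u(2\cos\vartheta)=\sin i\vartheta/\sin\vartheta$. Fix a real place $v_1$ and put
$$\Lambda(t)=\sum_{v\ne v_1}\log^+(1/|u|_v),\qquad X_0=C_0^d\Delta,$$
where $C_0$ is a large absolute constant.

\begin{lemma}\label{lem:random}
If $n$ is large and $d$ is large in terms of $n$, there is $t\in\oo_k$ such that $X_0\le t\le3X_0$ at $v_1$, $|t|_v\le1$ for $v\ne v_1$, $t^2-4$ is a non-square modulo $\pp_0$, and
$$\tfrac13|\mathcal Q_t|-\tfrac32\Lambda(t)\ge nd/100 .$$
\end{lemma}

\begin{proof}
Let $\phi$ be a smooth function of integral $1$, positive on $(-1,1)$ and zero elsewhere. Consider a box with centres $c_v$, radii $r_v$ and size $Y\ge\Delta$ relative to $\fg$. Poisson summation gives
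\begin{equation}\label{eq:poisson}
\sum_{t\in t_0+\fg}\prod_v\phi\Bigl(\frac{t_v-c_v}{r_v}\Bigr)=Y\Delta^{-1/2}\bigl(1+O(C^d\Delta/Y)\bigr).
\end{equation}
Indeed, $\hat\phi(\xi)\ll(1+|\xi|)^{-3}$, every non-zero $\xi\in\fg^{-1}\mathfrak d^{-1}$ has $\prod_v|r_v\xi_v|\ge Y/\Delta$, and $\sum_\xi\prod_v(1+|r_v\xi_v|)^{-2}\le C^d$ by \eqref{eq:trivial}.

Fix a class modulo $\pp_0$ on which $t^2-4$ is a non-square. Pick $t$ in this class at random, with probability proportional to $\phi(t_{v_1}/X_0-2)\prod_{v\ne v_1}\phi(t_v)$. If $C_0$ is large, \eqref{eq:poisson} has two consequences as $d\to\infty$.

First, $t$ is asymptotically uniform modulo each $\pp\in\mathcal Q$. At least $(q-1)/4$ classes put $\pp$ in $\mathcal Q_t$, so $\mathbb E|\mathcal Q_t|\ge|\mathcal Q|/5\ge nd/25$.

Second, for $v\neq v_1$, the probability that $t_v$ lies in a given interval of length $\rho\ge e^{-d}$ is $O(\rho)$. The condition $|u|_v\le s$ confines $t_v$ to $O(i)$ intervals of length $O(s/i)$, so it has probability $O(s)$ for $s\ge ie^{-d}$. Also $u$ is a non-zero algebraic integer whose conjugates are at most $i$ at $v\ne v_1$ and at most $(3X_0)^i$ at $v_1$. So $\log(1/|u|_v)\le C_nd$ always. It follows that $\mathbb E\log^+(1/|u|_v)\ll1$ and $\mathbb E\Lambda\ll d$, with absolute constants.

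The expectation of $\frac13|\mathcal Q_t|-\frac32\Lambda$ is therefore at least $nd/75-O(d)$.
\end{proof}

\subsection{The dependence on the degree}
\begin{proof}[Proof of Theorem \ref{thm:sharp}(2)]
Take $t$ from Lemma \ref{lem:random}. Let $A$ be ramified exactly at $\pp_0$ and at the $d-1$ places $v\ne v_1$. None of these places splits in $k(\sqrt{t^2-4})$, so there is a maximal order $\OO$ and $\beta\in\OO^1$ of trace $t$. By Lemma \ref{lem:vol}(2), the covolume $V_0$ of $\Gamma_0$ is at most $C^d\Delta^{3/2}$ for large $d$.

Put $\gamma=\beta^i$ and $\fn=(u)$. We have $\gamma\in u\beta+\oo_k$, so $\gamma$ is scalar modulo $\fn$ and $\gamma^2\equiv1\pmod\fn$. Modulo $\pp\in\mathcal Q_t$ we can choose coordinates with $\gamma\equiv\mathrm{diag}(\sqrt{-1},-\sqrt{-1})$. In particular $\pp\nmid\fn$.

Let $\Gamma'$ be the group of $g\in\OO^1$ such that $g\equiv1\pmod\fn$ and, modulo each $\pp\in\mathcal Q_t$, one of $\pm g$ is upper unipotent. The sign may depend on $\pp$. The element $\gamma$ normalizes $\Gamma'$ and $\gamma^2\in\Gamma'$. Let $\Gamma$ be the image of $\Gamma'\cup\gamma\Gamma'$. Then
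$$[\Gamma_0:\Gamma]\ge\frac{\N\fn^3}{4\zeta_k(2)}\prod_{\pp\in\mathcal Q_t}\frac{q^2-1}2 .$$
An $\OO^1$-conjugate of $\gamma$ lies in $\gamma\Gamma'$ as soon as it is upper triangular modulo every $\pp\in\mathcal Q_t$, whichever way its eigenvalues are ordered. This happens with probability $\prod2/(q+1)$. Since $q>100$,
\begin{equation}\label{eq:gain}
\frac{\fix(\gamma)}{[\Gamma_0:\Gamma]^{1/2}}\ge C^{-d}\,\N\fn^{3/2}\prod_{\pp\in\mathcal Q_t}\Bigl(\frac{2(q-1)}{q+1}\Bigr)^{1/2}\ge C^{-d}\,\N\fn^{3/2}e^{|\mathcal Q_t|/3}.
\end{equation}

Take $R=\ell(\gamma)+1$. A hyperbolic element of $\Gamma_0$ has $|\tr^2-4|_{v_1}\ge4^{-d}$ by the product formula, so its translation length is $\gg2^{-d}$. Hence \eqref{eq:fix} gives $I_\Gamma(R)\gg2^{-d}\fix(\gamma)$. Moreover $|u|_{v_1}\gg x^{1/2}/X_0$, so
\begin{equation}\label{eq:normn}
\N\fn\gg x^{1/2}X_0^{-1}e^{-\Lambda(t)} .
\end{equation}
Combining these bounds with \eqref{eq:gain}, \eqref{eq:disc} and Lemma \ref{lem:random}, we find for large $n$ that
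$$\log\frac{I_\Gamma(R)}{V^{1/2}x^{3/4}}\ge\frac13|\mathcal Q_t|-\frac32\Lambda(t)-O(d\sqrt n\log n)\ge\frac{nd}{200}.$$
Lemma \ref{lem:random} implies $\Lambda(t)\le nd$, while $x\ge X_0^i$ and $i/n\to\infty$ with $n$. So \eqref{eq:normn} gives $\N\fn\ge x^{2/5}$, whence $V\ge x$ and $x\le V^{1/2}x^{3/4}$. Finally $\log(Vx)\ll_nd$. Given $C$, choose $n$ large with $n>200(C+1)$. The assertion then holds for a small $c=c(n)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}(3)]
With the same $k$ and $t$, let $A=\bigl(\frac{-1,\,t^2-4}k\bigr)$. It is split at $v_1$ and at all primes of $\mathcal Q$, and it is ramified at all $v\ne v_1$. Its ramified primes divide $2(t^2-4)$, so $\log V_0\ll d\sqrt n\log n$. Choose $\OO$ containing an element $\gamma$ with $\gamma^2=-1$. Define $\Gamma$ as above, with $\fn=(1)$ and with $\mathcal Q$ in place of $\mathcal Q_t$. Then \eqref{eq:gain} still holds. The centralizer of $\gamma$ in $\Gamma_0$ is cyclic of order $O(d^2)$, so \eqref{eq:fix} gives
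$$I_\Gamma^*(1)\gg d^{-2}\fix(\gamma)\ge V^{1/2}e^{nd/20}$$
for large $n$. Since $\log V\ll_nd$, the assertion follows.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{The thin part}
\begin{proof}[Proof of Corollary \ref{cor:thin}]
The integrand defining $I^*_\Gamma(R)$ is at least $1$ on the $R$-thin part, and $I_\Gamma^*=I_\Gamma$ if $\Gamma$ is torsion-free. The upper bounds therefore follow from Theorem \ref{thm:main}(2) and (1). The exponent $1/2$ is optimal by \eqref{eq:thinlower} with $R$ constant.

For the last assertion, omit the condition modulo $M$ in Section \ref{sec:fixed}. Then $\Gamma$ is normal in the fixed co-compact lattice $\Gamma_0$, so every point of $\HH$ is within bounded distance of the axis of a conjugate of $\gamma$ lying in $\Gamma$. Every point is thus moved by at most $\ell(\gamma)+O(1)=(\frac2{3h}+o(1))\log V$.
\end{proof}

\subsection{Exceptional eigenvalues}
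\begin{proof}[Proof of Corollary \ref{cor:density}]
We follow \cite{SX}. Choose $R\ge2$ with $x\asymp V^2$ and put $f=\mathbf 1_{\B(R/2)}*\mathbf 1_{\B(R/2)}$. This function is positive definite and supported in $\B(R)$. Its value at distance $r$ is the volume of the intersection of two balls, which is $\ll x^{1/2}e^{-hr/2}$.

For $0\le s\le1/2$, the spherical function with eigenvalue $h^2(\frac14-s^2)$ is $\gg e^{-h(1/2-s)r}$ at distance $r$. So $f$ acts by a scalar $\gg x^{1/2+s}$ on each eigenfunction counted by $N_\Gamma(s)$. The trace formula and Theorem \ref{thm:main}(1) give
$$N_\Gamma(s)\,x^{s}\ll V+\sum_{1\le r\le R+1}e^{-hr/2}I^*_\Gamma(r)\lessapprox V+V^{1/2}x^{1/4}+x^{1/2}\ll V,$$
where $r$ runs over integers. Since $x^s\asymp V^{2s}$, this is the required bound.
\end{proof}

\end{document}
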